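# Counting multicurves by self-intersection: Euler's product and the Weil–Petersson measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Dehn–Thurston coordinates to multicurves with self-intersections. We prove that the multicurves with any given coordinates, counted by self-intersection number, have generating function $\prod_{j\ge1}(1-q^j)^{-3|\chi|}$. On a closed surface we deduce an asymptotic formula for the number of topological types of filling multicurves with $K$ self-intersections. For a random such type, the infimum of the length function is asymptotic to $\pi\sqrt{2|\chi|K}$, and the minimizing metric equidistributes with respect to the Weil–Petersson measure. We also determine the growth rate of the number of curve types, as conjectured by Aougab and Souto, and answer a question of Parlier.

## 1. Introduction

Let $S$ be a compact connected oriented surface of genus $g$ with $r$ boundary components and Euler characteristic $\chi<0$. A *curve* is an unoriented, primitive, non-peripheral free homotopy class. A *multicurve* is a finite, possibly empty, multiset of curves, which need not be simple or disjoint. Write $I(\gamma)$ for its minimal number of double points, so that $I(\gamma)=\frac12 i(\gamma,\gamma)$ for the bilinear intersection form $i$. A *type* is an orbit of the mapping class group.

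### Previous results

Gaster [Ga] asked how the infimum of the length of $\gamma$ over Teichmüller space is controlled by $K=I(\gamma)$. The bound $O(\sqrt K)$ was proved in [AGPS], and Aougab and Souto [AS] obtained $4\sqrt{2|\chi|K}$.

Aougab and Souto used this to bound the number $\mathcal O(K)$ of types of curves with $I\le K$ on a closed surface, improving on Sapir [Sa1]. In terms of double points, their arguments give
$$\pi\sqrt{2|\chi|}\le\liminf\frac{\log\mathcal O(K)}{\sqrt K}\le\limsup\frac{\log\mathcal O(K)}{\sqrt K}\le4\sqrt{2|\chi|}.$$
(Their lower bound is written for $i(\gamma,\gamma)=2K$.) They conjectured that the lower bound is sharp.

On a fixed hyperbolic surface $X$, Erlandsson and Souto [ES] computed the asymptotic ratio of multicurves with $I=K$ to simple multicurves for $K=1,2$. For bounds uniform in $K$, the best result is Parlier's [Pa], following Sapir [Sa2] and Torkaman [To]. Encoding multicurves by partitions, he bounds the number with length at most $L$ and $I\le K$ by a polynomial in $L$ times $e^{2\pi\sqrt{|\chi|K}}$, with $|\chi|+1$ in place of $|\chi|$ when $X$ is closed.

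Let $h_X(\varepsilon)$ be the exponential growth rate of this count when $K=\varepsilon L^2$. Parlier asks whether $h_X(\varepsilon)/\sqrt\varepsilon\to\pi\sqrt{2|\chi|}$ as $\varepsilon\to0$.

### New results

Put $d=3|\chi|$ and define $p_d$ by
$$\sum_K p_d(K)q^K=\prod_{j\ge1}(1-q^j)^{-d}.$$
The Hardy–Ramanujan–Meinardus formula [An, Ch. 6] gives
$$p_d(K)\sim 2^{-1/2}(d/24)^{(d+1)/4}K^{-(d+3)/4}e^{\pi\sqrt{2|\chi|K}}.\tag{1}$$

Fix a hyperbolic metric with geodesic boundary and a pants decomposition, whose interior curves we call *cuffs*. For each cuff $c$, fix a lift $\tilde c$. Its endpoints cut the circle at infinity into two arcs, which we order starting from the same endpoint of $\tilde c$. A geodesic crossing $\tilde c$ is a pair $(u,v)$ with one point in each arc. Choose points $\xi_c,\eta_c$ in the two arcs, each an endpoint of another boundary line of the adjacent lifted pair of pants.

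Set $n_c(\gamma)=i(\gamma,c)$. If $n_c>0$, count lifts $(u,v)$ of $\gamma$ with multiplicity and set
$$\tau_c(\gamma)=\#\{u<\xi_c,\ v>\eta_c\}-\#\{u>\xi_c,\ v<\eta_c\}.\tag{2}$$
If $n_c=0$, let $\tau_c$ be the multiplicity of $c$ in $\gamma$.

The vector $z(\gamma)=(n_c,\tau_c)_c$ lies in the usual Dehn–Thurston set $\Lambda$. This consists of the integer vectors such that $n_c\ge0$, the sum of the $n_c$ around each pair of pants is even, and $\tau_c\ge0$ whenever $n_c=0$.

**Theorem A.** For every $z\in\Lambda$ and every $K\ge0$, exactly $p_d(K)$ multicurves satisfy $z(\gamma)=z$ and $I(\gamma)=K$.

The case $K=0$ is the Dehn–Thurston theorem. On a pair of pants, Theorem A says that there are exactly $p_3(K)=1,3,9,22,51,\dots$ multicurves with $K$ self-intersections.

**Theorem B.** Let $X$ be a hyperbolic structure on $S$ with geodesic boundary.

1. For all $L\ge1$ and $K\ge0$,
$$\#\{\gamma:\ell_X(\gamma)\le L,\ I(\gamma)\le K\}\le C_X\,L^{6g-6+2r}e^{\pi\sqrt{2|\chi|K}}.$$
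2. If $S$ is closed, then $h_X(\varepsilon)=\min\{1,\pi\sqrt{2|\chi|\varepsilon}\}$ for every $\varepsilon>0$.
3. If $S$ is closed, then for every $K$,
$$\lim_{L\to\infty}\frac{\#\{\gamma:\ell_X(\gamma)\le L,\ I(\gamma)=K\}}{\#\{\gamma:\ell_X(\gamma)\le L,\ I(\gamma)=0\}}=p_d(K).$$

The values $p_d(1)=3|\chi|$ and $p_d(2)=\frac92|\chi|(|\chi|+1)$ agree with [ES].

Now let $S$ be closed. The length of a filling multicurve $\gamma$ has a unique minimizer $X_\gamma$ in Teichmüller space $\mathcal T$ [Ke]. Normalize the Weil–Petersson volume to be Lebesgue measure in Fenchel–Nielsen coordinates [Wo], and let $V_g$ be the orbifold volume of moduli space.

**Theorem C.** The number $N_g(K)$ of types of filling multicurves with $I=K$ satisfies
$$N_g(K)\sim 2^{3-2g}\,V_g\left(\frac{K}{\pi^2(g-1)}\right)^{3g-3}p_{6g-6}(K)\qquad(K\to\infty).$$
If $\gamma$ is chosen uniformly among these types, then
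$$\frac1{\sqrt K}\inf_{X\in\mathcal T}\ell_X(\gamma)\longrightarrow 2\pi\sqrt{g-1}$$
in probability. Moreover, the law of $X_\gamma$ converges to the Weil–Petersson probability measure on moduli space.

**Theorem D.** There are constants $c_g,C_g>0$ such that, for $K\ge1$,
$$c_gK^{-1/2}\le \mathcal O(K)\,e^{-\pi\sqrt{2|\chi|K}}\le C_gK^{(6g-7)/4}.$$
In particular, $\log\mathcal O(K)\sim\pi\sqrt{2|\chi|K}$.

For connected curves we do not determine the exact power of $K$. Nor do we determine the worst-case constant in Gaster's question; Theorem C gives the typical one.

Sections 2–4 prove Theorem A by elementary means, detecting crossings through maximal common subpaths as in Cohen–Lustig [CL]. Section 5 proves Theorem B. Section 6 shows that a random multicurve with given coordinates is close to a Liouville current. It uses Fristedt's conditioning device [Fr], and its local statements are analogues of Starr's limit shape for Mallows permutations [St]. Section 7 proves Theorems C and D.

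## 2. Tables

Put $\langle m\rangle=\prod_{j=1}^m(1-q^j)$ for $0\le m\le\infty$. For finite $m$, put $[m]!=\langle m\rangle/(1-q)^m$. In Sections 2–4, identities are in $\mathbb Z[[q]]$.

A *table* is an array $M=(m_{ij})$ of non-negative integers with linearly ordered rows and columns. Its *margins* are its row sums $a_i$ and column sums $b_j$. Define
$$\operatorname{inv}M=\sum_{i<i',\ j>j'}m_{ij}m_{i'j'},\qquad \operatorname{wt}M=\frac{q^{\operatorname{inv}M}}{\prod\langle m_{ij}\rangle}.$$
In a $2\times2$ table we allow diagonal entries to be *blank*. They do not occur in $\operatorname{inv}M$, and we omit them from the product.

A *periodic table* is invariant under a simultaneous shift of rows and columns, and has total $0<n<\infty$ per period. For such a table, inversions and products are taken modulo the shift. Given a cut $\xi$ among the rows and a cut $\eta$ among the columns, its *flux* is
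$$\sum_{i<\xi,\ j>\eta}m_{ij}-\sum_{i>\xi,\ j<\eta}m_{ij}.$$

**Lemma 1.** The sum of $\operatorname{wt}M$ equals:

- **(a)** $\langle n\rangle/(\prod\langle a_i\rangle\prod\langle b_j\rangle)$, over tables with given margins of finite total $n$;
- **(b)** $1/(\langle a_2\rangle\langle b_2\rangle)$, over $2\times2$ tables with $m_{11}$ blank and with $a_2,b_2$ given;
- **(c)** $1/\langle\infty\rangle$, over $2\times2$ tables with blank diagonal and with $m_{12}-m_{21}$ given;
- **(d)** $(1-q^n)/(\prod\langle a_i\rangle\prod\langle b_j\rangle)$, over periodic tables with given margins and flux.

These are forms of classical identities of MacMahon, Durfee and Bott; see [An, BB]. We give the proof because we will reuse it.

*Proof.* Divide $\{1,\dots,n\}$ into consecutive blocks of sizes $a_i$, and also into consecutive blocks of sizes $b_j$. A permutation $f$ determines a table: $m_{ij}$ counts the elements of row block $i$ sent to column block $j$.

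To recover $f$ from $M$, split each row block among the columns, split each column block among the rows, and choose a bijection in each cell. These choices account for disjoint sets of inversions. Their generating functions are $[a_i]!/\prod_j[m_{ij}]!$, $[b_j]!/\prod_i[m_{ij}]!$ and $[m_{ij}]!$. The remaining inversions number $\operatorname{inv}M$. Hence
$$(1-q)^n\sum_{f\mapsto M}q^{\operatorname{inv}f}=\operatorname{wt}M\cdot\prod\langle a_i\rangle\prod\langle b_j\rangle.\tag{3}$$
Summing over $M$ gives (a). Letting one or both diagonal entries tend to infinity gives (b) and (c).

For (d), use *affine permutations*: bijections $f:\mathbb Z\to\mathbb Z$ with $f(i+n)=f(i)+n$. Count their inversions modulo translation by $n$. Equation (3) holds with the same proof. Place both cuts between $0$ and $1$. Replacing $f$ by $f+1$ raises the flux by one and preserves inversions.

Let $v_1<\dots<v_n$ be the values $f(1-n),\dots,f(0)$ in increasing order. Put
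$$E=f(\mathbb Z_{\le0})=\{v_j-mn:m\ge0\},\qquad g_k=\#\big(E\cap(v_k,v_{k+1})\big)\quad(1\le k<n).$$
Then $v_{k+1}$ is the $(g_k+1)$-th integer above $v_k$ that is not congruent modulo $n$ to any of $v_1,\dots,v_k$. So, for fixed flux, $f$ is freely specified by the integers $g_k\ge0$ and the permutation $f_0$ giving the relative order of $f(1-n),\dots,f(0)$. Counting inversions between each pair of residue classes gives
$$\operatorname{inv}f=\operatorname{inv}f_0+\sum_{i<j}\Big\lfloor\frac{v_j-v_i}n\Big\rfloor=\operatorname{inv}f_0+\sum_kkg_k.\tag{4}$$
For the second equality, note that the sum over $j$ counts the points of $E\setminus\{v_1,\dots,v_n\}$ above $v_i$, and so equals $\sum_{k\ge i}g_k$.

Thus $\sum_fq^{\operatorname{inv}f}=[n]!/\langle n-1\rangle$, and (3) gives (d). ∎

## 3. Systems of lines in a tree

A *path* in a tree is finite, unoriented and non-backtracking, and $|w|$ denotes its number of edges. A *line* is a bi-infinite unoriented non-backtracking path. We use two actions of a group $\Gamma$ on a planar tree $T$. In each, certain paths are called *recorded*.

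**Case I.** Here $\Gamma=\pi_1P$ for a pair of pants $P$, and $T$ is the trivalent universal cover of a theta-graph spine of $P$. Each boundary line of $\tilde P$ runs parallel to a *face line* of $T$, which always turns the same way. A path is recorded if it lies in no face line. Equivalently, it contains a *zigzag*: a path of length three that turns left then right, or right then left.

**Case II.** Here $\Gamma=\pi_1S$, and $T$ is dual to the lifted cuffs. Every path of length at least two is recorded.

In both cases, paths of length at least two have trivial stabilizer, and no element reverses an edge. In Case I this holds because the action is free. In Case II it holds because $\Gamma$ is torsion-free, preserves orientation, and has no non-trivial element preserving two distinct lifted cuffs.

For $k\ge3$, a *$k$-datum* $\nu$ assigns integers $n_w\ge0$ to the recorded paths of length at most $k$. The assignment must be $\Gamma$-invariant and supported on finitely many orbits. For recorded $w$ with $|w|<k$, it must satisfy
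$$n_w=\sum_xn_{xw}=\sum_yn_{wy}.\tag{5}$$
Here $x$ and $y$ run over the edges extending $w$ at its two ends.

Order both sets of edges starting from the same side of $w$. For every path $w$ with $1\le|w|\le k-2$, this gives a table $M_w=(n_{xwy})$, whose unrecorded entries are blank. In Case I, two entries are blank if $w$ is an edge, and one is blank if $w$ is a longer unrecorded path. In Case II, the table of an edge is periodic or zero.

Define
$$\operatorname{cost}\nu=\sum_{1\le|w|\le k-2}\operatorname{inv}M_w,\qquad W(\nu)=q^{\operatorname{cost}\nu}\,\frac{\prod_{|w|=k-1}\langle n_w\rangle}{\prod_{|w|=k}\langle n_w\rangle}.$$
The sum is over orbits of paths, and the products are over orbits of recorded paths.

A *system* $\mathcal L$ is an invariant multiset of lines, each containing a recorded path. We require that, counting multiplicity, there are only finitely many orbits of pairs consisting of a line and a recorded path of length three on it.

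Counting the lines through $w$ gives a $k$-datum for every $k$. Conversely, a compatible sequence of data comes from a unique system. Indeed, by (5) it determines a finite multiset of lines through each recorded path of length three, and these multisets agree on overlaps.

Let $\operatorname{cost}\mathcal L=\sum_w\operatorname{inv}M_w$. This counts, with multiplicity, the orbits of pairs of lines that meet in a finite path of positive length and have linked ends.

**Lemma 2.** Let $\nu$ be a $k$-datum.

**(i)** Its extensions $\nu'$ to level $k+1$ are obtained by choosing independently, for each orbit of paths $w$ of length $k-1$, a table $M_w$ with the margins prescribed by $\nu$. The weight $W(\nu')$ is proportional to $\prod_w\operatorname{wt}M_w$, and $\sum_{\nu'}W(\nu')=W(\nu)$.

**(ii)** We have
$$W(\nu)=\sum_{\mathcal L}\frac{q^{\operatorname{cost}\mathcal L}}{\prod_\alpha\langle m_\alpha\rangle}.\tag{6}$$
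Here $\mathcal L$ runs over the systems of finite cost extending $\nu$, the index $\alpha$ runs over the orbits of non-periodic lines of $\mathcal L$, and $m_\alpha$ is the multiplicity.

*Proof.* (i) Each orbit of recorded paths of length $k+1$ is one entry of one table. Each new equation (5) prescribes one margin of one table. By definition,
$$W(\nu')=q^{\operatorname{cost}\nu}\prod_{|u|=k}\langle n_u\rangle\prod_w\operatorname{wt}M_w.$$
Each orbit of recorded paths $u$ of length $k$ occurs as a margin twice, once for each end. By Lemma 1(a,b), the last product therefore sums to
$$\prod_{|w|=k-1}\langle n_w\rangle\Big/\prod_{|u|=k}\langle n_u\rangle^2.$$
This proves (i).

(ii) Fix a system $\mathcal L$ of finite cost.

*Structure of $\mathcal L$.* A line containing infinitely many recorded paths of length three is periodic, by the pigeonhole principle. Non-periodic lines therefore occur only in Case I, and they end in two *tails* along face lines. The same argument shows that two distinct lines share only finitely many recorded paths of length three.

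There are finitely many orbits of pairs of lines sharing a recorded path. Hence two distinct lines sharing a sufficiently long recorded path must share a tail. Also, a line running along a face line for sufficiently long must be in one of its tails.

All tails along a given face line point in the same direction. Otherwise, take two lines with opposite tails. Translating one along the face line produces infinitely many orbits of linked pairs, contradicting finite cost.

*Extensions are eventually forced.* If $w$ is recorded and $M_w$ has two non-zero rows and two non-zero columns, then two lines meet exactly in $w$. This is impossible for long $w$. If $w$ is long and unrecorded, no line through $w$ leaves the face line at the end toward which the tails point, so one margin vanishes. In both situations the margins determine $M_w$. Thus, for large $k$, the $k$-datum of $\mathcal L$ is *settled*: it has exactly one extension to each higher level.

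*The eventual weight.* Put $\psi(n)=\frac1n\log\langle n\rangle$. Call the recorded subpaths of a line its *windows*. Then
$$\sum_{|w|=k}\log\langle n_w\rangle=\sum_\alpha m_\alpha\sum_w\psi(n_w),$$
where $\alpha$ now runs over all orbits of lines. The inner sum runs over the length-$k$ windows of one line in $\alpha$, modulo its stabilizer.

We compare $k$ with $k+1$ for large $k$. On a periodic line every window has $n_w=m_\alpha$, and the number of windows does not change. Its contributions cancel.

Number the vertices of a non-periodic line by $\mathbb Z$. Prolong the window $[i,i+k]$ by one edge to the right if $i\ge-k/2$, and to the left otherwise. The new edge is far out in a tail, so $n_w$ does not change. This produces each window of length $k+1$ exactly once, except for one central window. That window reaches far into both tails, so it has $n_w=m_\alpha$. The eventual value of $W$ is therefore the summand in (6).

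*Passing to the limit.* Fix $K$. The unsettled extensions of $\nu$ with cost at most $K$ form a finitely branching tree. An infinite branch would be a system of finite cost that never settles. By König's lemma, the tree is finite.

At a sufficiently high level, every extension of cost at most $K$ is therefore settled. By (i), its weight and cost do not change afterwards. Iterating (i) up to this level proves (6) modulo $q^{K+1}$. ∎

## 4. Proof of Theorem A

### One pair of pants

An *arc* in $P$ is an orbit of unordered pairs of distinct boundary lines of $\tilde P$. A *pattern* $\rho$ is a finite multiset of arcs and curves in $P$.

Orient each boundary line $b$ from $b^-$ to $b^+$ so that its face line turns right. Represent the arc $\{b,b'\}$ by the line from $b^+$ to $b'^+$ in the tree of Case I. Represent curves by their axes.

A pattern is then a system of finite cost, and we write $I(\rho)$ for this cost. Since $T$ is trivalent, $I(\rho)$ counts all orbits of pairs of lines with four distinct linked ends.

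**Proposition 3.** Let $n_1,n_2,n_3\ge0$ have even sum. Summing over the patterns with $n_i$ arc endpoints on the $i$-th boundary component,
$$\sum_\rho\frac{q^{I(\rho)}}{\prod_{\text{arcs }\alpha}\langle m_\alpha\rangle}=\langle\infty\rangle^{-3}.$$

*Proof.* Consider any system. For an edge $e$ of the theta graph, let $s_e$ be the number of left-right zigzags with middle edge $e$, minus the number of right-left ones. These two kinds do not depend on the direction of travel.

Decompose each line into maximal runs of equal turns. Each zigzag ends two runs, one along each boundary component adjacent to its middle edge. A finite run has one zigzag of each kind at its ends. A tail has just one, which is left-right exactly when the tail turns right going outward. So if $e,e'$ are the edges adjacent to boundary component $i$, then
$$s_e+s_{e'}=\#\{\text{right-turning tails at }i\}-\#\{\text{left-turning tails at }i\}.$$

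In a system of finite cost, both kinds of tail cannot occur at the same boundary component. The patterns in the statement are therefore exactly the systems of finite cost with
$$s_e=\tfrac12(n_i+n_j-n_k),\tag{7}$$
where $e$ separates boundary components $i$ and $j$, and $k$ is the third.

A 3-datum consists of three tables with blank diagonal, and its weight $W$ is the product of their weights. By Lemma 1(c), the 3-data satisfying (7) have total weight $\langle\infty\rangle^{-3}$. Now apply Lemma 2(ii). ∎

### Gluing

A multicurve $\gamma$ induces a pattern $\rho_P$ in each of the $|\chi|$ pairs of pants. Let $r_c$ be the multiplicity of the cuff $c$ in $\gamma$. The components of $\gamma$ that cross cuffs form a system $\mathcal L$ in the tree of Case II. Every system in that tree arises in this way, since its lines are periodic. The counts of $\mathcal L$ on paths of length two are the arc multiplicities $m_\alpha$.

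We claim that
$$I(\gamma)=\sum_PI(\rho_P)+\operatorname{cost}\mathcal L+\sum_cr_cn_c.\tag{8}$$
The last term counts the crossings involving a cuff. Consider two other crossing lifts. If they cross a common lifted cuff, they are counted once in $\operatorname{cost}\mathcal L$. Otherwise they meet exactly one common lifted pair of pants, and are counted once in its pattern. Conversely, every pair counted on the right crosses. This proves (8).

Fix $z\in\Lambda$ and patterns with the numbers of endpoints prescribed by $z$, with none on $\partial S$. A compatible 3-datum in Case II consists of one periodic table for each cuff with $n_c>0$. The margins of this table are arc multiplicities, and by (2) its flux must be $\tau_c$. Each arc occurs as a margin twice. Lemmas 1(d) and 2(ii) give
$$\sum_{\mathcal L}q^{\operatorname{cost}\mathcal L}=\frac{\prod_{c:\,n_c>0}(1-q^{n_c})}{\prod_\alpha\langle m_\alpha\rangle}.$$

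If $n_c>0$, summing $q^{r_cn_c}$ over $r_c\ge0$ cancels the factor $1-q^{n_c}$. If $n_c=0$, then $r_c=\tau_c$ is prescribed. The multicurves with coordinates $z$ and the given patterns therefore have generating function
$$\prod_P\frac{q^{I(\rho_P)}}{\prod_{\alpha\text{ in }P}\langle m_\alpha\rangle}.\tag{9}$$
By Proposition 3, summing over the patterns gives $\langle\infty\rangle^{-3|\chi|}$. ∎

## 5. Counting by length

We recall two sets of facts about closed surfaces.

**Currents** [Bo]. The space $\mathcal C$ of geodesic currents is locally compact, and weighted curves are dense in it. The form $i$ extends continuously to $\mathcal C$, and $i(\mu,\mu)=0$ exactly for measured laminations.

Each $X\in\mathcal T$ has a Liouville current $\lambda_X$, with $i(\lambda_X,\cdot)=\ell_X$. The sets $\{\ell_X\le L\}$ are compact. The map $X\mapsto\lambda_X$ is a proper embedding, and
$$i(\lambda_X,\lambda_Y)\ge\pi^2|\chi|,\quad\text{with equality exactly when }X=Y.\tag{10}$$
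For cyclically ordered points $a,b,c,e$ of the unit circle,
$$\lambda_X([a,b]\times[c,e])=\log\frac{|a-c|\,|b-e|}{|a-e|\,|b-c|}.\tag{11}$$

**Random closed geodesics** [La, §1.2 and Theorem 1.3(A)]. There are asymptotically $e^L/2L$ curves of length at most $L$ on $X$. If $\gamma_L$ is uniform among them, then $\gamma_L/L\to\lambda_X/(\pi^2|\chi|)$ in probability. For a constant $\kappa$, the variable $(I(\gamma_L)-\kappa L^2)/L$ converges in distribution. Continuity of $i$ identifies $\kappa=1/(2\pi^2|\chi|)$.

*Proof of Theorem B.* (1) The sets of geodesics in (2) are relatively compact, so
$$|z(\gamma)|\le C\ell_X(\gamma).\tag{12}$$
Thus only $O(L^{6g-6+2r})$ values of $z$ occur. For $q=e^{-1/t}$, comparison with an integral gives $-\log\langle\infty\rangle\le\pi^2t/6$. For $K\ge1$, choose $t$ so that
$$2K=\pi^2|\chi|t^2.\tag{13}$$
Then
$$\sum_{k\le K}p_d(k)\le q^{-K}\langle\infty\rangle^{-d}\le e^{\pi\sqrt{2|\chi|K}}.\tag{14}$$
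Theorem A gives the bound, including when $K=0$.

(2) Part (1) gives the upper bound $\pi\sqrt{2|\chi|\varepsilon}$. The upper bound $1$ holds because the product of $(1-e^{-s\ell_X(\gamma)})^{-1}$ over all curves converges for $s>1$.

For any positive $a<\min\{1,\pi\sqrt{2|\chi|\varepsilon}\}$, almost all curves of length at most $aL$ have $I\le\varepsilon L^2$. This gives the lower bound. Parlier counts oriented multicurves with distinct components. These have $o(L)$ components, so his convention gives the same rate.

(3) Let $\bar\gamma$ be the unique simple multicurve with $z(\bar\gamma)=z(\gamma)$. The number of simple multicurves of length at most $L$ is asymptotic to a positive multiple of $L^d$ [Mi, Proposition 3.1]. By (12) and Theorem A, discarding the coordinates with some $n_c<\delta L$ changes either count by $O(\delta L^d)$ for large $L$. It therefore suffices to prove
$$\ell_X(\gamma)-\ell_X(\bar\gamma)=o(L)$$
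uniformly when $I(\gamma)\le K$, $|z(\gamma)|\le CL$ and all $n_c\ge\delta L$.

First, $\ell_X(\gamma)=O(L)$. By Proposition 3, only finitely many arcs and curves can occur in the patterns. There are $O(L)$ arcs, and at most $K$ components that cross no cuff. By (3), the table at a cuff $c$ comes from an affine permutation $f$ with at most $K$ inversions, so $|f(i)-i-\tau_c|\le K$. Each strand therefore winds around $c$ a bounded number of times. This proves the length bound, which applies to $\bar\gamma$ as well.

After passing to a subsequence, $\gamma/L$ and $\bar\gamma/L$ converge to measured laminations with all $n_c>0$. These have no atoms on cuffs. By recurrence, they give no mass to geodesics sharing an endpoint with a lifted cuff. So (2) passes to the limit, and the two laminations have equal coordinates.

By the Dehn–Thurston theorem, the numbers $n_c$ determine a lamination up to twisting along the cuffs. Twisting by $s$ along $c$ changes $\tau_c$ by $\pm s$ and fixes the other coordinates. Hence the two limits coincide. ∎

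## 6. The limit shape

From now on $S$ is closed, so $d=6g-6$. Define $t$ by (13) and put $q=e^{-1/t}$.

Replacing counts by Liouville measure defines coordinates $z(X)$ for $X\in\mathcal T$. Let $s$ be the signed distance between the projections of $\xi$ and $\eta$ to $\tilde c$. Formula (11) gives
$$\lambda_X\{u<\xi,\ v>\eta\}=\log(1+e^s),\qquad\lambda_X\{u>\xi,\ v<\eta\}=\log(1+e^{-s}).\tag{15}$$
The flux is therefore $s$. Thus $n_c(X)$ is the length of $c$, and $\tau_c(X)$ is the Fenchel–Nielsen twist, up to sign and the addition of a function of the lengths. Consequently
$$z:\mathcal T\to\mathbb R_{>0}^{3g-3}\times\mathbb R^{3g-3}$$
is a diffeomorphism taking Weil–Petersson volume to Lebesgue measure.

**Theorem 4.** Suppose that $K\to\infty$, that $z_K\in\Lambda$, and that $z_K/t\to z(X)$. Choose $\gamma$ uniformly among the multicurves with coordinates $z_K$ and $I(\gamma)=K$. Then $\gamma/t\to\lambda_X$ in probability.

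Write $\lambda=\lambda_X$. Say that random variables $Y_t$ converge *rapidly* to $y$ if, for each $\varepsilon>0$, the probability that $|Y_t-y|>\varepsilon$ decays exponentially in $t$.

The next two lemmas hold along every sequence of parameters with the stated limit. By a diagonal argument, their estimates for a given $\varepsilon$ are uniform for parameters near that limit. They therefore also apply when the parameters are random and converge rapidly.

**Lemma 5.** Let $U_1,U_2,V_2,V_1$ be non-degenerate arcs with disjoint interiors, in this cyclic order, with $U_1$ adjacent to $U_2$ and $V_1$ adjacent to $V_2$. Put $\lambda_{ij}=\lambda(U_i\times V_j)$.

Choose a $2\times2$ table $M$ from a family in Lemma 1(a), (b) or (c), with probability proportional to $\operatorname{wt}M$. Assume that its blank entries are those with $\lambda_{ij}=\infty$. If the prescribed quantities divided by $t$ converge to those of $(\lambda_{ij})$, then $m_{ij}/t\to\lambda_{ij}$ rapidly for every non-blank entry.

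*Proof.* Write $U_i=[u_{i-1},u_i]$ and $V_j=[v_j,v_{j-1}]$. By (11) and Ptolemy's relation,
$$(e^{\lambda_{12}}-1)(e^{\lambda_{21}}-1)=(1-e^{-\lambda_{11}})(1-e^{-\lambda_{22}}).\tag{16}$$
Indeed, both sides equal
$$\frac{|u_0-u_1|\,|u_1-u_2|\,|v_0-v_1|\,|v_1-v_2|}{|u_0-v_1|\,|u_2-v_1|\,|u_1-v_0|\,|u_1-v_2|}.$$

The family of tables has one parameter: add one to both off-diagonal entries and subtract one from each non-blank diagonal entry. This step multiplies the weight by
$$\frac{q^{m_{12}+m_{21}+1}(1-q^{m_{11}})(1-q^{m_{22}})}{(1-q^{m_{12}+1})(1-q^{m_{21}+1})},$$
where blank entries are read as $\infty$.

This ratio decreases along the family. Its scaling limit is strictly decreasing, and equals $1$ at $(\lambda_{ij})$ by (16). Beyond distance $\varepsilon t/2$ from $t(\lambda_{ij})$, the weights therefore decay geometrically at a rate independent of $t$. This proves the lemma. ∎

**Lemma 6.** Choose an affine permutation $f$ of period $n$ and flux $\sigma$ with probability proportional to $q^{\operatorname{inv}f}$. If $n/t\to\ell>0$ and $\sigma/t\to s$, then
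$$t^{-1}\#\{i\le0:f(i)>0\}\to\log(1+e^s)\quad\text{rapidly}.$$

*Proof.* Shift $f$ to have flux zero, and use the notation of the proof of Lemma 1. Put $H(y)=\#\{m\in E:m>y\}$. The required count is $H(-\sigma)$, so it suffices to show that $H(ty)/t\to\log(1+e^{-y})$ rapidly.

By (4), the $g_k$ are independent geometric variables with ratios $q^k$. Put $G_k=\sum_{j=k}^{n-1}g_j$ for $k\ge1$, and $G_0=\infty$. For $0<x\le\ell$, Chernoff's bound gives the rapid convergence
$$\frac{G_{\lfloor xt\rfloor}}t\to\int_x^\ell\frac{du}{e^u-1}=\log\frac{1-e^{-\ell}}{1-e^{-x}}.\tag{17}$$

The reflection $\tilde f(i)=1-f(1-i)$ has the same law as $f$. It has $\tilde E=1-(\mathbb Z\setminus E)$ and, for integers $y$,
$$\tilde H(y)=H(-y)-y.$$
It suffices to prove the desired limit for deterministic sequences in which (17) holds for both $f$ and $\tilde f$. A diagonal argument then shows that any given accuracy requires only finitely many of the estimates (17), which gives rapid convergence.

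Let $k=\#\{j:v_j\le y\}$. Since $E-n=E\setminus\{v_1,\dots,v_n\}$, we have
$$H(y)-H(y+n)=n-k,\qquad G_{k+1}\le H(y+n)\le G_k.\tag{18}$$
If $H(0)/t\to\infty$ along a subsequence, then (17) and (18) force both $E$ and $\tilde E$ to contain all but $o(t)$ integers of $(-n,n]$. This contradicts the formula for $\tilde E$.

Since $H$ changes by at most one at each integer, we may pass to a subsequence along which $H(ty)/t$ converges locally uniformly to a finite function $h(y)$. Equations (17) and (18) give
$$h(y+\ell)=\log\frac{1-e^{-\ell}}{1-e^{-x}},\qquad x=\ell-h(y)+h(y+\ell)>0.$$
Rearranging,
$$e^{h(y+\ell)}-1=e^{-\ell}\big(e^{h(y)}-1\big).$$
So $e^{h(y)}=1+\phi(y)e^{-y}$ for an $\ell$-periodic function $\phi$.

The same holds for $\tilde h(y)=h(-y)-y$, so $\tilde h(y)\to0$ as $y\to\infty$. But $e^{\tilde h(y)}=e^{-y}+\phi(-y)$. Hence $\phi\equiv1$. ∎

*Proof of Theorem 4.* First give every multicurve with coordinates $z_K$ the probability $\langle\infty\rangle^dq^{I(\gamma)}$. By Theorem A, (1) and (14), the event $I(\gamma)=K$ has probability at least $cK^{-(d+3)/4}$. Rapid convergence therefore survives conditioning on this event.

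The identities (6) and (9) hold for real $0<q<1$, since the series being summed have non-negative coefficients. By Lemma 2(i), we may thus sample $\gamma$ in two stages. First sample the patterns, level by level, in the trees of Case I. Then sample $\mathcal L$, level by level, in the tree of Case II. Given the earlier levels, each new table has law proportional to $\operatorname{wt}$.

In either tree, let $\lambda_w$ be the Liouville measure of the geodesics whose associated line contains $w$. Almost every geodesic crosses infinitely many lifted cuffs in both directions, so it defines a line in Case II. It also defines an arc, and hence a line in Case I, for each lifted pair of pants that it meets.

*Step 1: paths in a pair of pants.* Let an edge of the tree lie on the face lines of $b$ and $b'$. Up to a null set, a geodesic's line contains this edge exactly when the geodesic crosses the geodesic from $b^-$ to $b'^-$. Each table $(\lambda_{xwy})$ therefore has the form in Lemma 5, and its infinite entries are the unrecorded ones.

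Equation (7) holds for each arc. By summation it holds for $\lambda$, with the cuff lengths in place of the $n_i$. Lemma 5 now gives $n_w/t\to\lambda_w$ rapidly for zigzags, and then by induction for every recorded path.

*Step 2: arc multiplicities.* Let $\lambda_\alpha$ be the measure of the geodesics crossing both boundary lines of a lift of the arc $\alpha$. Let $R_k$ count, modulo $\Gamma$, the finite maximal runs of length at least $k$ along face lines. Counting each run at its end facing $b^+$ expresses $R_k$ as a sum of finitely many $n_w$ with $|w|=k+1$.

So $R_k/t$ converges rapidly to its Liouville analogue $R_k(\lambda)$. Since $R_2(\lambda)<\infty$, dominated convergence gives $R_k(\lambda)\to0$ as $k\to\infty$.

Let $w$ be a window of $\alpha$ containing all its zigzags and $k$ further edges in each tail. Any other line through $w$ must leave one of these tails. For a given tail, different lines give inequivalent pairs (line, run), because the runs begin at the same zigzag. Hence
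$$0\le n_w-m_\alpha\le2R_k,$$
and likewise for $\lambda$. It follows that $m_\alpha/t\to\lambda_\alpha$ rapidly.

The totals also converge, since $\sum m_\alpha=\frac12(n_1+n_2+n_3)$ and the same identity holds for $\lambda$. Therefore $t^{-1}\sum c_\alpha m_\alpha\to\sum c_\alpha\lambda_\alpha$ rapidly for any bounded coefficients $c_\alpha$.

*Step 3: paths across cuffs.* Consider the table at $\tilde c$ and any pair of cuts $\xi,\eta$ at endpoints of row and column intervals. The flux there differs from $\tau_c$ by a combination of arc multiplicities with bounded coefficients. After division by $t$, it converges rapidly to the Liouville flux.

By (3), Lemma 6 and (15), the count $t^{-1}\#\{u<\xi,\ v>\eta\}$ converges rapidly to its Liouville value. Each entry of the table is an alternating sum of four such counts. Thus $n_w/t\to\lambda_w$ rapidly for $|w|=3$.

For longer paths we use induction. The margins of $M_w$ and their total converge rapidly after division by $t$, and hence so do all partial sums of margins. Merge the rows into two consecutive groups, and do the same for the columns. By (3), the merged table has the law from Lemma 1(a), so Lemma 5 applies. Taking alternating sums again gives the individual entries. Thus $n_w/t\to\lambda_w$ rapidly for all recorded paths in Case II.

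*Step 4: convergence of currents.* Condition on $I(\gamma)=K$. By (13), we now have $i(\gamma/t,\gamma/t)=i(\lambda,\lambda)$. Let $Q_w$ be the set of geodesics crossing all the lifted cuffs in $w$. It remains to show the following: if currents $\mu_j$ satisfy $i(\mu_j,\mu_j)=i(\lambda,\lambda)$ and $\mu_j(Q_w)\to\lambda(Q_w)$ for all recorded $w$, then $\mu_j\to\lambda$.

The intersection of two sets $Q_w$ is empty or is another such set. So convergence also holds on finite unions. Around $\lambda$-almost every geodesic, the sets $Q_w$ shrink to that geodesic. Hence
$$\liminf\mu_j(U)\ge\lambda(U)\quad\text{for every open set }U\text{ of geodesics}.\tag{19}$$

By (19) and compactness of the unit tangent bundle, there is $c>0$ such that, for large $j$, every unit geodesic segment is crossed by $\mu_j$-mass at least $c$. Therefore $c\,\ell_X(\mu_j)\le i(\mu_j,\mu_j)$, and the sequence is precompact.

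By (19), any limit has the form $\lambda+\nu$ for a current $\nu$. Then
$$i(\lambda,\lambda)=i(\lambda+\nu,\lambda+\nu)\ge i(\lambda,\lambda)+2\ell_X(\nu),$$
so $\nu=0$. ∎

## 7. Counting types

### The scaling limit

Consider the measures on $\mathcal C$ given by
$$\mathfrak m_K=\frac1{t^dp_d(K)}\sum_{I(\gamma)=K}\delta_{\gamma/t}.$$
They are invariant under the mapping class group.

**Proposition 7.** For every continuous compactly supported function $F$ on $\mathcal C$,
$$\int F\,d\mathfrak m_K\longrightarrow2^{3-2g}\int_{\mathcal T}F(\lambda_X)\,d\mathrm{vol}_{WP}(X).$$

*Proof.* By Theorem A, the left side is $t^{-d}\sum_{z\in\Lambda}\mathbb E_zF(\gamma/t)$, where $\mathbb E_z$ averages over the multicurves with coordinates $z$ and $I=K$. By (12), only a bounded set of values $z/t$ contributes.

The $2g-2$ parity conditions defining $\Lambda$ satisfy exactly one relation, because the dual graph of the pants decomposition is connected. So $\Lambda$ has density $2^{3-2g}$. Theorem 4 and dominated convergence finish the proof. ∎

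### No escape of mass

Let $\mathcal F\subset\mathcal C$ be the open set of filling currents, those having positive intersection with every non-zero current. On a compact subset of $\mathcal F$, the functions $i(\mu,\cdot)$ are uniformly comparable to $\ell_X$. It follows that the mapping class group acts properly discontinuously on $\mathcal F$.

Call a multicurve *reduced* if every component takes part in a crossing. Filling multicurves and non-simple curves are reduced.

**Lemma 8.** A reduced multicurve with $I=K\ge1$ has a pants decomposition with $n_c\le C_g\sqrt K$ for every cuff.

*Proof.* Draw $\gamma$ as a 4-valent graph with $K$ vertices. Tile a regular neighbourhood $N$ by $K$ crosses, each made of five unit squares, with $\gamma$ along their midlines. Extend this flat metric to a Riemannian metric on $S$ of area at most $6K$.

A passage through $N$ that meets $\gamma$ has length at least one. It can be pushed to the edges of the tiling while multiplying its length by a bounded factor. Thus every essential closed curve of length $\ell$ has intersection number $O(\ell)$ with $\gamma$.

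Now take the hyperbolic metric in this conformal class. Bers' theorem and the collar lemma [Bu] give a pants decomposition whose cuffs have collars of modulus bounded below in terms of $g$. By the length–area inequality, each cuff has a representative of length $O(\sqrt K)$ in the first metric. ∎

**Lemma 9.** For every $\varepsilon>0$ there is a compact set $\mathcal K\subset\mathcal F$ with the following property. For large $K$, all but $\varepsilon t^dp_d(K)$ reduced types with $I=K$ have a representative with $\gamma/t\in\mathcal K$.

*Proof.* There are finitely many types of pants decompositions; fix coordinates for one of each type. A Dehn twist about $c$ shifts the columns of the table at $c$ by one period. It therefore changes $\tau_c$ by $\pm n_c$ and fixes the other coordinates. If $n_c=0$, then $\tau_c=0$ because $\gamma$ is reduced.

By Lemma 8, every reduced type thus has a representative with $0\le n_c,\tau_c\le Ct$ in one of these coordinate systems. By Theorem A, at most $O(\delta)t^dp_d(K)$ such representatives have some $n_c\le\delta t$, once $K$ is large.

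For the rest, $z/t$ lies in the image of a compact set $B\subset\mathcal T$. Let $\mathcal K$ be a compact neighbourhood of $\{\lambda_X:X\in B\}$ in $\mathcal F$. Theorem 4 holds along all convergent sequences, and hence uniformly on $B$. So the proportion of these representatives with $\gamma/t\notin\mathcal K$ tends to zero. ∎

### Proof of Theorem C

Pass to the quotient of $\mathcal F$ by the mapping class group. The quotient of $\mathfrak m_K$ gives each filling type the mass
$$\frac1{t^dp_d(K)\,|\mathrm{Stab}(\gamma)|}.$$
By Proposition 7 and Lemma 9, these measures converge weakly to $2^{3-2g}$ times the orbifold Weil–Petersson measure. Their total masses converge as well.

We next remove the stabilizer weights. By Lemma 9 we may work on a compact subset of $\mathcal F$, where only finitely many mapping classes have fixed points. A class acting non-trivially on $\mathcal T$ has a closed fixed set of limiting measure zero. The only other non-trivial class is the hyperelliptic involution $\iota$ in genus two.

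An $\iota$-invariant multicurve is a sum of pairs $\beta+\iota\beta$ and invariant curves $\beta$. On a fixed $X$, there are $O(e^{R/2})$ such summands of length at most $R$. For pairs, this follows from the count of closed geodesics. An invariant curve either double covers a closed geodesic of $X/\iota$, or is determined by an arc of half its length between Weierstrass points. In both cases, the bound follows by counting orbit points in a hyperbolic ball.

Hence $\sum_{\gamma=\iota\gamma}e^{-0.6\,\ell_X(\gamma)}<\infty$. The number of invariant $\gamma$ with $\gamma/t$ in the neighbourhood $\{\ell_X<\frac32\pi^2|\chi|\}$ of $\lambda_X$ is therefore
$$O\big(e^{0.9\pi^2|\chi|t}\big)=o(p_d(K)).$$
Finitely many such neighbourhoods cover any compact set of Liouville currents. Types with non-trivial stabilizer are thus negligible in every genus. We obtain
$$N_g(K)\sim2^{3-2g}V_g\,t^dp_d(K),\qquad t^2=\frac K{\pi^2(g-1)}.$$

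Finally, suppose that $\gamma/t\to\lambda_X$ along a sequence. By compactness of the space of projective currents, $i(\gamma/t,\nu)/i(\lambda_X,\nu)\to1$ uniformly over non-zero currents $\nu$. By (10),
$$\ell_{X_\gamma}(\gamma)/t\to\pi^2|\chi|\qquad\text{and}\qquad i(\lambda_X,\lambda_{X_\gamma})\to\pi^2|\chi|.$$
Properness of the Liouville embedding and the equality case of (10) give $X_\gamma\to X$.

The remaining two assertions now follow from the weak convergence on the quotient, since $\pi^2|\chi|t=2\pi\sqrt{(g-1)K}$. ∎

### Proof of Theorem D

By Lemma 9 and Proposition 7, the number of reduced types with $I=k$ is $O(k^{3g-3}p_d(k))$. There are finitely many types of simple curves. Summing over $k\le K$ and using (1) gives the upper bound.

For the lower bound we follow [AS], using Lalley's fluctuation theorem to sharpen the error. Fix $X$ and a compact neighbourhood $\mathcal K\subset\mathcal F$ of $\lambda_X/(\pi^2|\chi|)$. For a sufficiently large constant $C$ and all large $L$, at least half of the curves of length at most $L$ satisfy
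$$\gamma/L\in\mathcal K\qquad\text{and}\qquad I(\gamma)\le\frac{L^2}{2\pi^2|\chi|}+CL.$$
By proper discontinuity, each type occurs among these curves a bounded number of times. They therefore represent at least $ce^L/L$ types.

Take $L=\pi\sqrt{2|\chi|K}-C'$, with $C'$ large enough that these curves have $I\le K$. This gives the lower bound for large $K$, and decreasing $c_g$ covers the remaining values. ∎
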